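\documentclass[a4paper,UKenglish,cleveref,autoref,numberwithinsect]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\title{Nullstellensatz for Constraint Languages: Constant Degree and Modular Logspace}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Nullstellensatz for Constraint Languages}
\authorrunning{Claude}
\Copyright{Claude}

\newcommand{\CSP}{\textsc{CSP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\aug}{\mathfrak{n}}
\newcommand{\ModL}[1]{\mathsf{Mod}_{#1}\mathsf{L}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\runin}[1]{\par\smallskip\noindent\textbf{#1}\quad}

\begin{document}
\maketitle

\begin{abstract}
A Nullstellensatz refutation writes $1$ as a polynomial combination of given equations. When its degree is bounded, it can be found by solving one linear system. We determine, for every field, the finite constraint languages $\Gamma$ whose unsatisfiable instances all have such refutations of constant degree. In characteristic $p$ they are exactly the languages whose idempotent polymorphism algebra has Hagemann--Mitschke terms and whose affine divisors all have order a power of $p$. Every other language requires degree $\Omega(\log n)$.

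For a prime $p$, it follows that $\CSP(\Gamma)$ lies in $\ModL{p}$ for all these languages. This supplies the upper bound matching the $\ModL{p}$-hardness theorem of Larose and Tesson: the problem is $\ModL{p}$-complete whenever a nontrivial affine divisor occurs. In particular, every conservative $\CSP$ is $\NL$-hard or in $\oplus\mathsf{L}$. The proof builds on the reductions by interpolated sections of Bortolotti and Mastrolilli. We apply such substitutions to the objects dual to refutations, and round a dual object of large constant degree to a solution in a number of stages that depends only on $\Gamma$.
\end{abstract}

\section{Introduction}

A \emph{Nullstellensatz refutation} of the equations $f_1=\dots=f_m=0$ over a field $\F$ is an identity $\sum_i g_if_i=1$, and its \emph{degree} is the largest degree of a product $g_if_i$ \cite{BIKPP}. For a fixed degree, the coefficients of the $g_i$ are the unknowns of a linear system of polynomial size. Polynomial Calculus is stronger, because a polynomial obtained by cancellation may be multiplied again. Its search procedure therefore runs for an unbounded number of rounds, where Nullstellensatz has one. The difference is visible already for the induction principle, which has constant degree in Polynomial Calculus and degree $\Theta(\log n)$ in Nullstellensatz \cite{BussPitassi}.

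\runin{Nullstellensatz for a constraint language.}
We consider equations that encode an instance of the constraint satisfaction problem $\CSP(\Gamma)$, for a fixed finite language $\Gamma$ over a finite domain. We say that $\Gamma$ has \emph{constant degree over $\F$} if one bound on the degree suffices for all its unsatisfiable instances, and we ask which languages have this property. Atserias and Ochremiak \cite{AO} showed that questions of this kind are governed by polymorphisms, and asked for explicit answers in positive characteristic, where algebraic proofs reach beyond bounded width. They pose the question for Polynomial Calculus. For Nullstellensatz over $\F_p$ it amounts to asking which problems are solved by a fixed level of the $\mathbb{Z}_p$ hierarchy of Barto, Hadek and Zhuk \cite{BHZ}. They show that this hierarchy handles the dihedral group of order $8$ and equations modulo $p^2$.

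\runin{Degree versus space.}
Linear systems over $\F_p$ can be solved in the logspace counting class $\ModL{p}$ \cite{BDHM}, so constant degree has a consequence for the fine structure of $\mathsf{P}$. Larose and Tesson \cite{LT} attached a hardness result to each algebraic obstruction. A language without Hagemann--Mitschke terms is $\NL$-hard, and one with an affine divisor of characteristic $p$ is $\ModL{p}$-hard. The matching upper bound would say that a language with Hagemann--Mitschke terms, in which $p$ is the only characteristic that occurs, is in $\ModL{p}$. This was known for Boolean languages \cite{ABISV} and for conservative Maltsev languages \cite{BodirskyMoorhead}, and was open in general.

\runin{Our contributions.}
We answer both questions. A language has constant degree over a field of characteristic $p$ if and only if its algebra has Hagemann--Mitschke terms and all its affine divisors have order a power of $p$ (\cref{th:classification}). For a prime $p$, every such language is in $\ModL{p}$ (\cref{cor:modp}). This covers the cosets of every finite $p$-group, and yields dichotomies for all conservative languages and for all languages on three elements (\cref{cor:special}).

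Our starting point is the reduction framework of Bortolotti and Mastrolilli \cite{BM} for ideal membership. They interpolate a choice of witnesses, or a section of a surjection, and substitute the resulting polynomials into a derivation. We apply these substitutions to \emph{designs}, the signed measures that certify the absence of a refutation (\cref{sec:reductions}). Used as in \cite{BM}, they transfer the lower bounds.

The upper bound needs more, because a design does not stay consistent when we fix the value of one variable after another: each step costs one unit of degree. We show instead that \emph{all} variables with a given domain can be confined to proper subuniverses at once, at a cost independent of the instance (\cref{sec:algebras}). If the domain is covered by smaller algebras, we substitute a section of the cover. If it is affine, we substitute a section whose values lie in the group algebra of a $p$-group, where interpolation has bounded degree. What remains is a narrow class of simple algebras, for which the Hagemann--Mitschke terms let us alter one variable without releasing the others.

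\runin{Related work.}
Degree-preserving substitutions go back to Buss et al.\ \cite{BGIP} and were applied to constraint languages in \cite{AO}. Designs are the standard tool for Nullstellensatz lower bounds \cite{Buss}. On the algorithmic side, logspace algorithms are known for Maltsev languages of bounded width \cite{DalmauLarose}, for list homomorphisms to digraphs \cite{EHLR}, and for languages with both near-unanimity and Hagemann--Mitschke terms \cite{BKW,Kazda}. Delic and Syed \cite{DelicSyed} study Maltsev languages in logspace counting classes. Lichter and Pago \cite{LichterPago} show that several affine relaxations fail on a Maltsev language involving two primes.

We borrow minimal idempotent polynomials from tame congruence theory \cite{HM}, and the propagation of absorbing subuniverses along linked relations from Barto and Kozik \cite{BartoKozik}. Kazda \cite{Kazda} used Hagemann--Mitschke terms to control long chains of relations, and \cref{lem:terminal} is in the same spirit.

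\section{Preliminaries}\label{sec:prelim}

\runin{Instances and refutations.}
An \emph{instance} $\cT$ has finitely many variables $x$, each with a finite nonempty domain $D_x$, and a set of constraints of positive arity. Put $\Omega=\prod_xD_x$. For a partial assignment $\alpha$, let $[\alpha]\colon\Omega\to\F$ be the indicator of its extensions. We say that $\alpha$ \emph{violates} a constraint if it assigns the whole scope a tuple outside the relation. Define
\begin{align*}
P_k&=\mathrm{span}\{[\alpha]:\alpha\text{ assigns at most $k$ variables}\},\\
I_k&=\mathrm{span}\{[\alpha]:\alpha\text{ assigns at most $k$ variables and violates a constraint}\}.
\end{align*}
Note that $I_kP_j\subseteq I_{k+j}$. The \emph{degree} of an unsatisfiable instance is the least $k$ with $1\in I_k$. Up to a constant factor, this is its Nullstellensatz degree in the usual encoding by indicator variables, since polynomials modulo the domain axioms are functions on $\Omega$. It depends only on the characteristic $p$ of $\F$, so we take $\F=\F_p$, or $\F=\mathbb{Q}$ when $p=0$.

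\runin{Designs.}
A \emph{measure} is a function $\mu\colon\Omega\to\F$. We write $\mu(f)=\sum_u\mu(u)f(u)$ and call $\mu$ \emph{unital} if $\mu(1)=1$. Supports, marginals, products and images of measures have their usual meaning. A \emph{$k$-design} is a measure that vanishes on $I_k$. Equivalently, its marginal on each set of at most $k$ variables is supported on assignments that violate no constraint. By linear duality, $f\in I_k$ if and only if all $k$-designs vanish on $f$. In particular, a unital $k$-design exists exactly when $1\notin I_k$.

\runin{The algebra of a language.}
Let $\Gamma^*$ be the core of $\Gamma$ expanded by all singleton relations, and let $\bA(\Gamma)$ be the idempotent algebra of its polymorphisms; see \cite{BKrW} for these notions and for pp-interpretations. A \emph{divisor} of an algebra is a quotient of a subalgebra. An \emph{instance over $\bA$} has divisors of $\bA$ as domains and subuniverses of their products as relations.

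\begin{lemma}\label{lem:operations}
Consider an instance over $\bA$.
\begin{enumerate}
\item If $\mu$ is a $(k+j)$-design and $f\in P_j$, then $f\mu$ is a $k$-design.
\item If $t$ is a term and $\mu_1,\dots,\mu_q$ are $k$-designs, then the image $t(\mu_1,\dots,\mu_q)$ of their product under $t$ is a $k$-design. It is unital if all the $\mu_i$ are.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from $I_kP_j\subseteq I_{k+j}$. For the second, each marginal of the image is the image of the product of the corresponding marginals, and $t$ preserves the constraints.
\end{proof}

A \emph{Hagemann--Mitschke chain} \cite{Hagemann} is a sequence of ternary terms $h_0,\dots,h_s$ with
\[
h_0(x,y,z)=x,\qquad h_i(x,x,y)=h_{i+1}(x,y,y)\quad(0\le i<s),\qquad h_s(x,y,z)=z.
\]
In its presence every compatible quasi-order is symmetric: if $a\le b$, then $b=h_1(b,a,a)\le h_1(b,b,a)=h_2(b,a,a)\le\dots\le a$.

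An idempotent algebra is \emph{affine} if it carries an abelian group such that $x-y+z$ is a term operation and all term operations are affine maps. We call $\bA$ \emph{$p$-primary} if every affine divisor has order a power of $p$. For $p=0$ this means order $1$.

A subuniverse $C$ \emph{absorbs} $\bB$ if some term of arity at least $2$ takes values in $C$ whenever all but one of its arguments lie in $C$. For $Q\subseteq B\times B$ we write $C+Q=\{b:\exists c\in C\ (c,b)\in Q\}$. If $C$ is absorbing and $Q$ is a subdirect subuniverse, then $C+Q$ is absorbing. Subuniverses are nonempty unless stated otherwise.

\runin{Results we use.}
Let $\bA$ be finite and idempotent.
\begin{description}
\item[(A1)] $\bA$ has a Hagemann--Mitschke chain if and only if its variety omits the types $1$, $4$ and $5$ \cite[Theorem 9.14]{HM}. In that case it has a Taylor term, and every simple abelian divisor is affine over an elementary abelian group \cite{HM}.
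\item[(A2)] If $\bA(\Gamma)$ has no such chain, then $\Gamma^*$ pp-interprets $(\{0,1\};\le,\{0\},\{1\})$ \cite{LT}.
\item[(A3)] Let $\theta$ be a maximal congruence of a finite algebra, with quotient of type $3$ or $4$. There is a two-element set $U$, not contained in a $\theta$-class, such that restriction to $U$ preserves joins of congruences \cite[Lemmas 2.3 and 4.17]{HM}.
\item[(A4)] If a finite idempotent Taylor algebra $\bB$ has no proper absorbing subuniverse, then the only subdirect subuniverse of $\bB^2$ that is connected as a bipartite graph is $B^2$ \cite{BartoKozik}.
\end{description}

\section{Reductions by Substitution}\label{sec:reductions}

The reductions of \cite{BM} replace every variable of one system by an interpolant in the variables of another. As we work with functions on $\Omega$, the interpolation is implicit.

\begin{definition}
A \emph{substitution} from $\cT$ to $\cS$ is a map $r$ from the assignments of $\cT$ to those of $\cS$. It is \emph{$(d,D)$-sound} if $f\circ r\in I_D(\cT)$ for every $f\in I_d(\cS)$.
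\end{definition}

A $(d,D)$-sound substitution pulls refutations back, and it sends unital $D$-designs of $\cT$ to unital $d$-designs of $\cS$.

\subsection{Restrictions}

Our first substitution turns a statement about marginals into one about the support.

\begin{lemma}\label{lem:retract}
Let $\emptyset\ne C_x\subseteq D_x$ for every $x$. Suppose that all marginals of $\mu$ on at most $d$ variables are supported in the sets $C_x$. Then some measure supported in $\prod_xC_x$ has the same marginals on at most $d$ variables.
\end{lemma}

\begin{proof}
Apply to each coordinate a map $D_x\to C_x$ that fixes $C_x$ pointwise.
\end{proof}

Let $L^k_x=\{b\in D_x:[x=b]\notin I_k\}$ be the set of values not excluded in degree $k$. These sets decrease with $k$, and are nonempty when a unital $k$-design exists.

\begin{lemma}\label{lem:condition}
Let $\alpha$ assign $j$ variables, with $[\alpha]\notin I_{k+d+j}$ and $d\ge1$. Then there is a unital $d$-design supported on the extensions of $\alpha$ in $\prod_xL^k_x$.
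\end{lemma}

\begin{proof}
Take a $(k+d+j)$-design $\mu$ with $\mu([\alpha])\ne0$. Then $[\alpha]\mu/\mu([\alpha])$ is a unital $(k+d)$-design supported on extensions of $\alpha$. It vanishes on $[x=b]P_d$ whenever $b\notin L^k_x$. In particular the values of $\alpha$ lie in the sets $L^k_x$, and \cref{lem:retract} applies.
\end{proof}

\subsection{Pp-interpretations}

The next statement is the Nullstellensatz form of the reductions in \cite{AO,BM}. We include the proof because we need it over every field.

\begin{theorem}\label{th:transfer}
Suppose that $\Gamma^*$ pp-interprets a finite language $\Delta$. Every unsatisfiable instance $\cT$ of $\CSP(\Delta)$ with $n$ variables and constraints yields an unsatisfiable instance of $\CSP(\Gamma)$ with $O(n)$ variables and of degree $\Omega(\deg\cT)$.
\end{theorem}

\begin{proof}
Let $\pi$ be the surjection of the interpretation. Replace each variable by a block of variables constrained to the domain of $\pi$, and each relation by its $\pi$-preimage. Write out the pp-definitions with fresh witnesses. Add a variable $v_a$ for each element $a$ of the core, with a constraint $R(v_{a_1},\dots,v_{a_k})$ for each tuple of each core relation $R$. Replace every constraint $x\in\{a\}$ by $x=v_a$.

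The resulting instance $\cS$ is unsatisfiable. Indeed, in a solution the map $a\mapsto v_a$ would be an automorphism of the core. Composing with its inverse and then with $\pi$ would solve $\cT$.

Define $r$ on the blocks by a section of $\pi$, on the witnesses by a fixed choice depending on the scope of their constraint, and by $v_a\mapsto a$. Each variable of $\cS$ depends on $O(1)$ variables of $\cT$. Each constraint of $\cS$ holds under $r$ either always, or whenever the constraint of $\cT$ it came from holds. Thus $r$ is $(d,O(d))$-sound.

It remains to remove the equalities. Let $\sigma$ replace each variable by a representative of its class under the equality constraints. Summing along a path gives $[x=a]-[\sigma x=a]\in I_2$. Renaming one variable at a time, we get $f-f\circ\sigma\in I_{k+1}$ for all $f\in P_k$. Every element of $I_d$ for the collapsed instance has the form $f\circ\sigma$ with $f\in I_{d+O(1)}(\cS)$. Hence passing to the representatives is $(d,d+O(1))$-sound. Finally, the collapsed instance stays unsatisfiable, and keeps its designs, when we read it over $\Gamma$ instead of the core.
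\end{proof}

\begin{proposition}\label{prop:lower}
If $\bA(\Gamma)$ has no Hagemann--Mitschke chain, then $\CSP(\Gamma)$ requires degree $\Omega(\log n)$. If $\bA(\Gamma)$ is not $p$-primary, it requires degree $\Omega(n)$.
\end{proposition}

\begin{proof}
The system $1=x_1\le x_2\le\dots\le x_n=0$ requires degree $\Omega(\log n)$ over every field \cite{BussPitassi}. The first claim follows from (A2) and \cref{th:transfer}.

For the second, some affine divisor contains a subgroup $\mathbb{Z}_{p'}$ for a prime $p'\ne p$. Idempotent affine maps preserve every equation $\sum_i\pm x_i=c$, so $\Gamma^*$ pp-interprets these equations. The Tseitin systems modulo $p'$ on bounded-degree expanders require degree $\Omega(n)$ in characteristic different from $p'$ \cite{BGIP}. Over the larger group they keep their designs, and they remain unsatisfiable because their equations sum to $0=c$ with $c\ne0$. Apply \cref{th:transfer} again.
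\end{proof}

\section{Algebras}\label{sec:algebras}

Throughout this section $\bA$ is a finite idempotent $p$-primary algebra with a Hagemann--Mitschke chain, and all instances are over $\bA$. The following property drives the induction. It places no condition on the variables outside $Z$, whose domains may be larger than $\bB$.

\begin{definition}\label{def:shrinkable}
A divisor $\bB$ is \emph{shrinkable} if for every $d\ge1$ there is a $D$ with the following property. Let $Z$ be a set of variables with domain $\bB$ in an instance that has a unital $D$-design. Then there are proper subuniverses $C_z$ of $\bB$, for $z\in Z$, and a unital $d$-design supported on assignments with $z\in C_z$ for all $z\in Z$.
\end{definition}

\begin{lemma}\label{lem:round}
Suppose that all divisors $\bB$ with $2\le|B|\le N$ are shrinkable. For every $d$ there is a $D$ with the following property. If an instance has a unital $D$-design, and the variables in $Z$ have domains of size at most $N$, then it has a unital $d$-design whose support is constant on $Z$.
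\end{lemma}

\begin{proof}
Go through the finitely many isomorphism types of these divisors in order of decreasing size. For each type, shrink all variables of $Z$ that currently have it, and replace their domains by the $C_z$. These are smaller divisors, so at the end all domains in $Z$ are singletons.
\end{proof}

\subsection{Covered algebras}

A \emph{fibre} of a relation $R\subseteq B\times W$ is a set $\{b:(b,w)\in R\}$ with $w\in W$. It is \emph{full} if it equals $B$. We call $\bB$ \emph{covered} if there are divisors $\bD_1,\dots,\bD_t$, all smaller than $\bB$, and a subuniverse $R$ of $\bB\times(\bD_1\times\dots\times\bD_t)$ that projects onto $B$ and has no full fibre. An algebra with a nontrivial proper congruence is covered by the graph of the quotient map.

\begin{proposition}\label{prop:covered}
If $\bB$ is covered and all smaller divisors with at least two elements are shrinkable, then $\bB$ is shrinkable.
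\end{proposition}

\begin{proof}
For each $z\in Z$ add variables $z_1,\dots,z_t$ and the constraint $R(z,z_1,\dots,z_t)$. Choose a section $B\to\prod_iD_i$ of $R$ and substitute it for the new variables. This substitution is $(D,D)$-sound, so the extended instance has a unital $D$-design. For $D$ large enough, \cref{lem:round} gives a unital $(d+t)$-design that is constant on the new variables.

Let $C_z$ be the fibre of $R$ over the values of $z_1,\dots,z_t$. It is a proper subuniverse, by idempotency. Every marginal on at most $d$ old variables is supported in the sets $C_z$, because we may add $z_1,\dots,z_t$ to the marginal. Discard the new variables and apply \cref{lem:retract}.
\end{proof}

\subsection{Affine algebras}

When $\bB$ is a vector space, the natural candidate for the values of $Z$ is the mean of the design. We will translate every point of the design back to this mean. Translations are performed by terms, which also act on the other variables, so we first make that action a $p$-group.

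\begin{lemma}\label{lem:sylow}
Let $\bB$ be an affine divisor of order a power of the prime $p$, and let $\bar z=(z_1,\dots,z_q)$. There are terms $e(u,\bar z)$ and $\tau(u,a,a',\bar z)$ such that:
\begin{enumerate}
\item on $\bB$ we have $e(u,\bar z)=u$ and $\tau(u,a,a',\bar z)=u+a-a'$;
\item for every divisor $\bD$ and $\bar z\in D^q$, there is a $p$-group of permutations of $U=e(D,\bar z)$ that contains $\tau(\cdot,a,a',\bar z)|_U$ for all $a,a'\in\Sg(\bar z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ consist of the term operations $t(u,a,a',\bar z)$ of $\bA$ that act on $\bB$ as $u+\eta_t(a,a',\bar z)$ for some function $\eta_t$. It is a finite monoid under composition in $u$. Let $M_0$ be the submonoid of operations independent of $a$ and $a'$. Take an idempotent $e$ in the minimal ideal of $M_0$. Then $\eta_e=0$, and $G=eM_0e$ is a group, which acts on each set $e(D,\bar z)$. Let $S$ be a Sylow $p$-subgroup of $G$.

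A \emph{site} is a tuple $(\bD,a,a',\bar z)$ with $a,a'\in\Sg(\bar z)$. At a site, $a$ and $a'$ are values of terms in $\bar z$. Substituting these terms shows that each $t\in eMe$ acts on $e(D,\bar z)$ as some element of $G$ does. Record for each $t\in eMe$ its permutations at all sites, together with $\eta_t$. These records form a finite group $H$. Let $S'$ be a Sylow $p$-subgroup of $H$ that contains the image of $S$.

At each site, $H$ and $G$ induce the same permutation group, and the image of $S$ is a Sylow subgroup of it. So $S'$ induces the same permutations as $S$, and this group does not depend on $a,a'$. The functions $\eta_t$ form a $p$-group, so $S'$ maps onto it. It contains $a-a'$, since $u-a'+a$ is a term operation of $\bB$. Choose $\tau\in eMe$ with record in $S'$ and $\eta_\tau=a-a'$.
\end{proof}

\begin{proposition}\label{prop:affine}
Let $p$ be prime and let $\bB$ be an affine divisor over a nonzero $\F_p$-vector space. Then $\bB$ is shrinkable.
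\end{proposition}

\begin{proof}
Put
\[
J=|A|^d,\qquad d'=d+J^2,\qquad k_j=d+1+jd'|A|,\qquad D=k_{J+1},
\]
and let $\mu$ be a unital $D$-design. Let $\xi\colon\Omega\to V=B^Z$ be the projection. The \emph{mean} of a unital measure $\beta$ is $\sum_u\beta(u)\xi(u)$. Choose the origin of $V$ at the mean of $\mu$; the expression $u+a-a'$ does not depend on this choice. We construct a unital $d$-design supported on $\xi=0$.

Let $V_j$ be the set of means of unital $k_j$-designs. These are linear subspaces with $V_0\supseteq V_1\supseteq\dots\supseteq V_J$. If a linear form $\lambda$ vanishes on $V_j$, then $\lambda\circ\xi\in I_{k_j}$. Indeed, every $k_j$-design becomes unital after adding a multiple of $\mu$, so it vanishes on $\lambda\circ\xi$.

\medskip\noindent\textit{Normalisation.}
Let $\beta$ be a unital $k_{j+1}$-design. We claim that some measure $\tilde\beta$ has the same marginals on at most $d'$ variables, and is supported where $\xi\in V_j$ and $y\in L^{d+1}_y$ for all $y\notin Z$. The condition on the $y$ comes from \cref{lem:retract}. For the other one, substitute $\pi\xi$ for $\xi$, where $\pi$ is a linear projection onto $V_j$.

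A function of $d'$ variables is a polynomial in $\xi$ of degree at most $d'(|B|-1)$, whose coefficients depend on at most $d'$ variables outside $Z$. The substitution changes it by a sum of products $(\lambda\circ\xi)f$, where $\lambda$ is a coordinate of $\mathrm{id}-\pi$ and $f\in P_{d'|A|}$. Such products lie in $I_{k_{j+1}}$, which proves the claim. Note that $\tilde\beta$ is a unital $d'$-design with the same mean as $\beta$.

Let $\tilde\mu$ be the normalisation of $\mu$, supported on $\xi\in V_J$.

\medskip\noindent\textit{A $p$-group.}
For each $y\notin Z$ and $b\in L^{d+1}_y$, take a unital $d$-design supported on $y=b$ (\cref{lem:condition}). Let $\zeta$ be the product of $\mu$ and all these designs, a measure on $\Omega^q$. Take $e$ and $\tau$ from \cref{lem:sylow}, and fix $\bar z$ in the support of $\zeta$. At every $y\notin Z$, the entries of $\bar z$ include all of $L^{d+1}_y$. Let $U_y$ and $S_y$ be the set and the $p$-group given by the lemma at $y$.

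The $p$-group $G=V\times\prod_yS_y$ acts coordinatewise on $\Omega'=V\times\prod_yU_y\subseteq\Omega$. If $a,a'$ lie in the supports of normalised measures, then $\tau(\cdot,a,a',\bar z)$ acts on $\Omega'$ as an element of $G$ with $V$-component $\xi(a)-\xi(a')$.

Let $\mathcal{M}$ be the $\F_p[G]$-module of measures on $\Omega'$, and let $\mathcal{M}_0$ be the subspace of those supported on $\xi=0$. Let $\aug$ be the augmentation ideal of $\F_p[G]$, with $\aug^l=\F_p[G]$ for $l\le0$. We use two facts.
\begin{description}
\item[(N1)] Measures in $\aug^J\mathcal{M}$ have zero marginals on at most $d$ variables. Indeed, the marginals on such a set form a module of dimension at most $J$, on which $\aug$ acts nilpotently.
\item[(N2)] If $w$ is a polynomial of degree $i$ on $V$, then $(w\circ\xi)\,\aug^l\mathcal{M}\subseteq\aug^{l-i}\mathcal{M}$. Indeed, for a linear form $\lambda$ and $g\in G$, the commutator of $g$ with multiplication by $\lambda\circ\xi$ is a scalar multiple of $g$.
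\end{description}

\medskip\noindent\textit{Substituting a section.}
We define unital measures $\nu_J,\dots,\nu_0\in\mathcal{M}$ such that
\begin{equation}\label{eq:invariant}
\nu_j\text{ is supported on }\xi\in V_j\qquad\text{and}\qquad\nu_j\in\mathcal{M}_0+\aug^{J-j}\mathcal{M}.
\end{equation}
Start with $\nu_J=e(\tilde\mu,\bar z)$. Given $\nu_j$ with $j\ge1$, choose a basis $t_1,\dots,t_n$ of $V_j$. For each $i$, take a unital $k_j$-design with mean $t_i$, and let $\tilde\beta_i$ be its normalisation, supported on $\xi\in V_{j-1}$. These choices are made independently of $\bar z$. Put
\[
g_i=\sum_{a,a'}\tilde\beta_i(a)\,\tilde\mu(a')\;\tau(\cdot,a,a',\bar z)\ \in\ \F_p[G].
\]
Extend the coordinates with respect to the $t_i$ to linear forms $x_1,\dots,x_n$ on $V$, and let $y_i\in\{0,\dots,p-1\}$ represent $-x_i$. For $\epsilon\in\{0,\dots,p-1\}^n$, the function $w_\epsilon=\prod_i\binom{y_i}{\epsilon_i}$ is a polynomial of degree $|\epsilon|$ on $V$, and $w_\epsilon(0)=0$ if $\epsilon\ne0$. Write $(g-1)^\epsilon=\prod_i(g_i-1)^{\epsilon_i}$, in increasing order of $i$. By the binomial theorem, $\sum_\epsilon w_\epsilon\,(g-1)^\epsilon$ interpolates the section $\prod_ig_i^{y_i}$. We substitute its truncation:
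\begin{equation}\label{eq:step}
\nu_{j-1}=\sum_{|\epsilon|<J}(g-1)^\epsilon\big((w_\epsilon\circ\xi)\,\nu_j\big).
\end{equation}
Since $g_i-1\in\aug$, this measure is unital. It is supported on $\xi\in V_{j-1}$.

To check the second part of \eqref{eq:invariant}, let $\hat g_i$ be obtained from $g_i$ by replacing the $V$-component of every summand by its mean $t_i$. The map $g\mapsto g-1$ is a homomorphism from $G$ to $\aug/\aug^2$. Hence $g_i-\hat g_i\in\aug^2$, and so
\[
(g-1)^\epsilon-(\hat g-1)^\epsilon\in\aug^{|\epsilon|+1}.
\]
This difference is zero for $\epsilon=0$. For $\epsilon\ne0$, multiplication by $w_\epsilon\circ\xi$ kills $\mathcal{M}_0$, so $(w_\epsilon\circ\xi)\nu_j\in\aug^{J-j-|\epsilon|}\mathcal{M}$ by (N2). Therefore replacing $g$ by $\hat g$ in \eqref{eq:step} changes the sum by an element of $\aug^{J-j+1}\mathcal{M}$. Adding the terms with $|\epsilon|\ge J$ changes it by an element of $\aug^J\mathcal{M}$.

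After both changes, the part of $\nu_j$ lying over $v\in V_j$ is acted on by $\prod_i\hat g_i^{\,y_i(v)}$, which translates $\xi$ by exactly $-v$. The result lies in $\mathcal{M}_0$, and \eqref{eq:invariant} follows.

\medskip\noindent\textit{Averaging.}
Write $\nu_0^{\bar z}$ for the last measure and put $\nu=\sum_{\bar z}\zeta(\bar z)\nu_0^{\bar z}$. It is unital. By \eqref{eq:invariant} and (N1), its marginals on at most $d$ variables give every $z\in Z$ the value $0$.

Finally, expand the $J$ steps \eqref{eq:step}. Each summand applies a composition of $e$ and copies of $\tau$ to $\bar z$ and to independent arguments drawn from normalised measures. The value of $\xi$ at an intermediate point is a signed sum of the values of $\xi$ at these arguments, and does not involve $\bar z$. The weights thus expand into monomials of total degree at most $J^2$ in the arguments.

So $\nu$ is a linear combination of images under terms of products whose factors are the factors of $\zeta$ and measures $f\tilde\beta$, with $f\in P_{J^2}$ and $\tilde\beta$ normalised. By \cref{lem:operations}, $\nu$ is a $d$-design. \Cref{lem:retract} concludes the proof.
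\end{proof}

\subsection{Simple non-abelian algebras}

We now fix a simple non-abelian divisor $\bB$ that is not covered. We first show that in a relation a coordinate over $\bB$ is either determined by a single other coordinate, or can take every value while all the others stay fixed.

\begin{lemma}\label{lem:joint}
Let $\theta$ be the kernel of a homomorphism from a subalgebra of a finite power of $\bB$ onto $\bB$. If none of the congruences $\theta_1,\dots,\theta_r$ is contained in $\theta$, then neither is their intersection.
\end{lemma}

\begin{proof}
By (A1) the quotient has type $3$. Take $U$ as in (A3). Each $\theta_i\vee\theta$ is the full congruence, and $\theta$ is trivial on $U$. So every $\theta_i$ relates the two elements of $U$.
\end{proof}

\begin{lemma}\label{lem:terminal}
If $\bB$ has a proper absorbing subuniverse, then it has one, $C$, such that $C+Q=B$ for every subdirect subuniverse $Q$ of $\bB^2$ that is not the graph of a bijection.
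\end{lemma}

\begin{proof}
Otherwise we can pass from each proper absorbing subuniverse to another one, and eventually $C+Q_1+\dots+Q_r=C$ with no $Q_i$ a bijection. Let $Q$ be an idempotent power of $Q_1\circ\dots\circ Q_r$. It is subdirect and transitive.

The elements $c$ with $c\mathrel{Q}c$ form a subuniverse on which $Q$ is a quasi-order, hence symmetric. Every $a$ satisfies $c\mathrel{Q}a\mathrel{Q}c'$ for two such elements. Then $c'\mathrel{Q}c$, and so $a\mathrel{Q}a$. Thus $Q$ is a congruence. Since $C+Q=C$ and $\bB$ is simple, $Q$ is the equality relation. It follows that, for each $i$, the nonempty sets $\{a\}+Q_1+\dots+Q_i$ with $a\in B$ are pairwise disjoint. They are therefore singletons, and every $Q_i$ is a bijection, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fibre}
Let $R$ be a subuniverse of $\bB\times\bB^Y$, with $Y$ finite, that projects onto the first factor and has a fibre with at least two elements. Then $R$ has a full fibre.
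\end{lemma}

\begin{proof}
We use induction on $|R|$. If no coordinate in $Y$ takes all values of $B$, the claim holds because $\bB$ is not covered. So suppose that $y\in Y$ does. Call $a,b$ \emph{twins} if they lie in a common fibre. The transitive closure of this relation is a nontrivial congruence, hence is $B^2$. So the projection $Q$ of $R$ to $y$ and the first coordinate is subdirect and connected.

Suppose that $\bB$ has no proper absorbing subuniverse. Then $Q=B^2$ by (A4). Fix $y$ to the value it has in a fibre with two elements. This gives a smaller relation that satisfies the hypotheses.

Otherwise take $C$ from \cref{lem:terminal}, absorbing with respect to a term $t$, and let $R'$ be the part of $R$ with $y\in C$. It is smaller than $R$ and projects onto $B$. Suppose that all its fibres have at most one element. Apply $t$ to arbitrary tuples of $R'$ in all positions but one, and in that position to either of two tuples of $R$ that agree on $Y$. Both results lie in $R'$ and agree on $Y$, so they are equal. Hence the value of $t$ on $B$ never changes when one argument is replaced by a twin. Then $t$ is constant, contradicting idempotency. So $R'$ satisfies the hypotheses as well.
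\end{proof}

Fix a shortest sequence of terms $h_0,\dots,h_s$ satisfying the Hagemann--Mitschke identities on $\bB$. Then $h_1$ is not the first projection on $B$. A subuniverse $C$ is \emph{$i$-closed} if $h_j(C,B,B)\subseteq C$ for all $j<i$. Since $h_j(c,w,w)=h_{j-1}(c,c,w)$, an $i$-closed $C$ satisfies
\begin{equation}\label{eq:safe}
h_j(c,w,w)\in C\qquad\text{for all }c\in C,\ w\in B,\ j\le i.
\end{equation}
Write $\cl_i(L)$ for the least $i$-closed subuniverse containing $L$. Every subuniverse is $1$-closed, and only $B$ is $(s+1)$-closed. Let $m$ be the largest index for which a proper $m$-closed subuniverse exists.

By \eqref{eq:safe}, the term $h_i$ cannot leave an $i$-closed set at a coordinate where its last two arguments agree. \Cref{lem:fibre} lets them disagree arbitrarily at one chosen coordinate.

\begin{proposition}\label{prop:simple}
A simple non-abelian divisor that is not covered is shrinkable.
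\end{proposition}

\begin{proof}
Put $k_0=d+2$, $k_{i+1}=k_i+d+1$ and $D=k_{m+1}$, and assume $Z\ne\emptyset$. Define $Z_0=Z$ and
\[
Z_i=\{x\in Z_{i-1}:\cl_i(L^{k_i}_x)=B\}\qquad(1\le i\le m).
\]
For $x\in Z_{i-1}\setminus Z_i$ put $C_x=\cl_i(L_x^{k_i})$, a proper $i$-closed subuniverse.

\medskip\noindent\textit{Ties.}
For $x,y\in Z$, let $Q_{xy}$ be the subuniverse of $\bB^2$ generated by the pairs $(a,b)$ with $[x=a][y=b]\notin I_{k_0}$. If $x\in Z_1$, then $Q_{xy}$ projects onto its first coordinate, since $[x=a]=\sum_b[x=a][y=b]$.

Call $x$ and $y$ \emph{tied} if $Q_{xy}$ is the graph of an automorphism $\varphi_{xy}$. In that case
\begin{equation}\label{eq:tie}
[x=a]-[y=\varphi_{xy}(a)]\in I_{k_0}\qquad\text{for all }a\in B.
\end{equation}
So $L^k_y=\varphi_{xy}(L^k_x)$ for $k\ge k_0$, and tied variables belong to the same sets $Z_i$.

Suppose that a closed walk of ties at $x\in Z_1$ composes to $\varphi$. Summing \eqref{eq:tie} along it gives $[x=a]-[x=\varphi(a)]\in I_{k_0}$. If $\varphi(a)\ne a$, multiplying by $[x=a]$ gives $[x=a]\in I_{k_0+1}$. Thus $\varphi$ fixes the generating set $L^{k_1}_x$ pointwise and is the identity. We may therefore choose proper $m$-closed subuniverses $C_x$, for $x\in Z_m$, with $C_y=\varphi_{xy}(C_x)$ whenever $x$ and $y$ are tied. Now $C_x$ is defined for every $x\in Z$.

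\medskip\noindent\textit{Columns.}
By \cref{lem:condition} there is a list $\mu_1,\dots,\mu_q$ of unital $d$-designs that includes:
\begin{enumerate}
\item for each generating pair $(a,b)$ of each $Q_{xy}$, one supported on $x=a$ and $y=b$;
\item for each $0\le i\le m$, $x\in Z$ and $b\in L^{k_{i+1}}_x$, one supported on $x=b$ and inside $\prod_yL^{k_i}_y$.
\end{enumerate}
A \emph{column of $x$} is a tuple $\gamma\in B^q$ in which each $\gamma_j$ is the value of $x$ at some point of the support of $\mu_j$. Columns of different variables are regarded as distinct. Let $F$ be the algebra of all vectors $(t(\gamma))_\gamma$, where $t$ is a $q$-ary term and $\gamma$ ranges over the columns of variables in $Z$. By \cref{lem:operations}, it suffices to find $f\in F$ with $f_\gamma\in C_x$ for every $x\in Z$ and every column $\gamma$ of $x$.

Let $F_i$ consist of the $f\in F$ that meet this requirement for all $x\notin Z_i$. So $F=F_0\supseteq F_1\supseteq\dots\supseteq F_m$. The designs in item 2 show that, for every column $\gamma$ of a variable $x$,
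\begin{equation}\label{eq:contains}
\emptyset\ne L^{k_{i+1}}_x\subseteq\pr_\gamma F_i\qquad(0\le i\le m).
\end{equation}

Let $\gamma$ be a column of $x\in Z_1$ and $\delta$ a column of $y$. Say that $\delta$ \emph{determines} $\gamma$ if $f_\gamma$ is a function of $f_\delta$ on $F$. By item 1, $\pr_{\gamma\delta}F$ contains $Q_{xy}$. So if $\delta$ determines $\gamma$, then that function is onto $B$ and hence bijective. It follows that $x$ and $y$ are tied and that $f_\delta=\varphi_{xy}(f_\gamma)$ for all $f\in F$. Let $Y_\gamma$ be the set of columns that do not determine $\gamma$.

\medskip\noindent\textit{Induction.}
We prove the following for $i=1,\dots,m$.
\begin{description}
\item[$(*)_i$] For every column $\gamma$ of a variable in $Z_i$, there are $v^b\in F_{i-1}$, for $b\in B$, that agree on $Y_\gamma$ and satisfy $v^b_\gamma=b$.
\end{description}
For $i=1$ we have $\pr_\gamma F=B$ by \eqref{eq:contains}. By \cref{lem:joint}, two elements of $F$ agree on $Y_\gamma$ and differ at $\gamma$. \Cref{lem:fibre} gives $(*)_1$.

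Assume $(*)_i$, and let $\gamma$ be a column of $x\in Z_i$. Let $H$ be a nonempty subset of $F_i$ defined by requiring $f_\delta$ to lie in a prescribed $i$-closed subuniverse, for some of the columns $\delta\in Y_\gamma$. We claim that
\begin{equation}\label{eq:closed}
\pr_\gamma H\text{ is $(i+1)$-closed.}
\end{equation}
It suffices to show that $h_j(f,v^a,v^b)\in H$ for all $f\in H$, $a,b\in B$ and $j\le i$. At a column of $y\notin Z_{i-1}$, all three arguments lie in $C_y$. A column of $y\in Z_{i-1}\setminus Z_i$ belongs to $Y_\gamma$, because $y$ is not tied to $x$. There $v^a$ and $v^b$ agree and $C_y$ is $i$-closed, so \eqref{eq:safe} applies. The same holds at the columns that define $H$. This proves \eqref{eq:closed}.

Now let $i<m$ and $x\in Z_{i+1}$. By \eqref{eq:contains} and \eqref{eq:closed} with $H=F_i$, we have $\pr_\gamma F_i=B$. Choose $c,a,b$ with $h_1(c,a,b)\ne c$, and $f\in F_i$ with $f_\gamma=c$. Since $h_1(u,w,w)=u$, the elements $f$ and $h_1(f,v^a,v^b)$ of $F_i$ agree on $Y_\gamma$ and differ at $\gamma$. \Cref{lem:fibre} gives $(*)_{i+1}$.

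\medskip\noindent\textit{Conclusion.}
Process the columns of the variables in $Z_m$ one at a time. We maintain that the set $H$ of all $f\in F_m$ meeting the requirement at the processed columns is nonempty. Initially this holds by \eqref{eq:contains}.

Let the next column $\gamma$ belong to $x$. If a processed column determines $\gamma$, then every $f\in H$ already has $f_\gamma\in C_x$, as the sets $C_x$ were chosen compatibly with the ties. Otherwise all processed columns lie in $Y_\gamma$. Then $\pr_\gamma H$ is $(m+1)$-closed by \eqref{eq:closed}, so it equals $B$ by the choice of $m$, and it meets $C_x$. When all columns are processed, any $f\in H$ is as required.
\end{proof}

The three cases combine as follows.

\begin{theorem}\label{th:upper}
Let $\bA$ be a finite idempotent $p$-primary algebra with a Hagemann--Mitschke chain. For every $r$ there is a $D$ such that every instance over $\bA$ with constraints of arity at most $r$ and a unital $D$-design has a solution.
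\end{theorem}

\begin{proof}
We show by induction on $|B|\ge2$ that every divisor $\bB$ is shrinkable. If $\bB$ is covered, use \cref{prop:covered}. Otherwise $\bB$ is simple. If it is non-abelian, use \cref{prop:simple}. If it is abelian, it is affine over an elementary abelian group by (A1). As $\bA$ is $p$-primary, $p$ is then a prime and the group is an $\F_p$-vector space, so \cref{prop:affine} applies.

\Cref{lem:round}, with $Z$ the set of all variables, now gives a unital $r$-design supported on a single assignment. That assignment violates no constraint.
\end{proof}

\section{The Classification}\label{sec:classification}

Putting the upper and lower bounds together, we obtain the main result.

\begin{theorem}\label{th:classification}
Let $\Gamma$ be a finite constraint language over a finite domain, and let $\F$ be a field of characteristic $p\ge0$. If $\bA(\Gamma)$ has a Hagemann--Mitschke chain and is $p$-primary, then all unsatisfiable instances of $\CSP(\Gamma)$ have Nullstellensatz refutations over $\F$ of degree $O(1)$. Otherwise some instances with $n$ variables require degree $\Omega(\log n)$, and even $\Omega(n)$ if $\bA(\Gamma)$ is not $p$-primary.
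\end{theorem}

\begin{proof}
A retraction onto the core sends a unital $D$-design of an instance to one of the same instance over the core. The latter is an instance over $\bA(\Gamma)$, so \cref{th:upper} gives the upper bound. The lower bounds are \cref{prop:lower}.
\end{proof}

\begin{corollary}\label{cor:modp}
Let $p$ be prime. If $\bA(\Gamma)$ has a Hagemann--Mitschke chain and is $p$-primary, then $\CSP(\Gamma)\in\ModL{p}$. If it also has an affine divisor with at least two elements, then $\CSP(\Gamma)$ is $\ModL{p}$-complete.
\end{corollary}

\begin{proof}
By \cref{th:classification}, an instance is satisfiable exactly when it has a unital $D$-design, for a constant $D$. This is a linear system over $\F_p$ in the marginals on at most $D$ variables: they must be consistent, have total mass $1$, and vanish on violating assignments. The system can be written down in logarithmic space, and its solvability is in $\ModL{p}$ \cite{BDHM}. Hardness is due to Larose and Tesson \cite{LT}.
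\end{proof}

The converse of \cref{cor:modp} is not claimed. The remaining languages are hard for $\NL$ or for $\ModL{p'}$ with $p'\ne p$ \cite{LT}, but $\NL$ is contained in the nonuniform version of $\oplus\mathsf{L}$ \cite{Wigderson}. The classification in \cref{th:classification} is unconditional.

In several familiar classes only one prime can occur. Recall that a language is \emph{conservative} if it contains all unary relations.

\begin{corollary}\label{cor:special}
\begin{enumerate}
\item Let $\Gamma$ consist of the singletons and finitely many cosets of subgroups of powers of a finite $p$-group. Then $\Gamma$ has constant degree over $\F_p$, and $\CSP(\Gamma)\in\ModL{p}$.
\item If $\Gamma$ is conservative, then $\CSP(\Gamma)$ is $\NL$-hard or in $\oplus\mathsf{L}$.
\item If the domain of $\Gamma$ has at most three elements, then $\CSP(\Gamma)$ is $\NL$-hard, in $\oplus\mathsf{L}$, or in $\ModL{3}$.
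\end{enumerate}
\end{corollary}

\begin{proof}
In the first item, $xy^{-1}z$ is a polymorphism and gives a chain with $s=2$. Subuniverses are cosets, and congruence classes on them are cosets of equal size. So all divisors have order a power of $p$.

In the other two items we may assume that a chain exists, since otherwise $\CSP(\Gamma)$ is $\NL$-hard \cite{LT}. Divisors of a conservative algebra are conservative, and $x-y+z$ is conservative only on groups of order at most $2$. So a conservative algebra is $2$-primary. An algebra with at most three elements is either $2$-primary or affine over $\mathbb{Z}_3$, and in the latter case it is $3$-primary. Apply \cref{cor:modp}.
\end{proof}

\section{Future work}

Our theorem identifies the languages of constant degree, but it does not separate the others into those of logarithmic and of polynomial degree. The constant in \cref{th:upper} is also very large, since \cref{prop:affine} exponentiates the degree each time it is used. The bounds of \cite{BHZ} for particular groups suggest that much smaller values suffice.

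When two primes occur, no single field works, by \cref{prop:lower}. The step for simple non-abelian algebras is valid over every field, and only the affine step depends on the characteristic. It would be interesting to alternate between fields and place every language with a Hagemann--Mitschke chain in a constant-depth hierarchy of modular logspace classes. Finally, one may ask whether the same condition bounds the degree of the cofactors for arbitrary low-degree members of the ideal, which is the static counterpart of the problem studied in \cite{BM}.

\end{document}
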